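\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\GB}{\textsc{Gb}}
\newcommand{\GBUH}{\textsc{Gbuh}}
\newcommand{\LP}{\ensuremath{LP}}
\newcommand{\LPp}{\ensuremath{LP^{+}}}
\newcommand{\Ex}{\mathbb{E}}

\title{Graph Balancing with Orientation Costs:\\ A Tight Tradeoff and a Makespan Below $7/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \textsc{Graph Balancing} with orientation costs, the edges of a weighted multigraph must be oriented so that both the largest weight entering a vertex (the makespan) and the total cost are small. We give one deterministic rounding framework and obtain from it:
$(1)$ a $(1.75+\gamma,\,1/(0.75+\gamma))$-approximation for every $0\le\gamma\le 1/4$, which improves the tradeoff of Schwartz and Yeheskel [ESA `19] and meets their linear programming lower bound on the whole range; and
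$(2)$ a $(101/60,\,3/2)$-approximation.
Since $101/60<1.684$, the second result improves the $1.75$-approximation of Ebenlendr, Kr\v{c}\'al and Sgall [SODA `08] even when there are no costs. It also improves the bound of $1.749$ that Jansen and Rohwedder [ICALP `19] proved for the integrality gap of the configuration LP. The framework stretches the fractional values of large edges, by an amount limited by their weight, and then applies Shmoys--Tardos rounding. We show that the relaxation behind $(2)$ has integrality gap at least $5/3$, and we extend both results to instances with light unrelated hyperedges.
\end{abstract}

\section{Introduction}

An instance of \textsc{Graph Balancing} (\GB) is a multigraph $G=(V,E)$, possibly with loops, with weights $p_e>0$. Each edge has to be oriented toward one of its endpoints. The \emph{load} of a vertex is the total weight oriented toward it, and the \emph{makespan} is the largest load. In scheduling terms, vertices are machines, and each edge is a job that can run on at most two machines and takes the same time on both.

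Ebenlendr, Kr\v{c}\'al and Sgall \cite{EKS} gave a $1.75$-approximation for the makespan and showed that a ratio below $1.5$ is NP-hard (see also \cite{AJMOZ}). Their ratio has remained the best known in polynomial time; see \cite{Sha1} for a recent account. Jansen and Rohwedder \cite{JR19} proved that the configuration LP has integrality gap at most $1.749$, by a local search that is not known to run in polynomial time.

Schwartz and Yeheskel \cite{SY} introduced the bicriteria version, in which orienting $e$ toward $u$ costs $c_{e,u}\ge0$. For a target $T$, let $C(T)$ be the least cost of an orientation with makespan at most $T$. An \emph{$(\alpha,\rho)$-approximation} either returns an orientation with makespan at most $\alpha T$ and cost at most $\rho\, C(T)$, or correctly reports that makespan $T$ is impossible. The algorithm of Shmoys and Tardos \cite{ST} is a $(2,1)$-approximation, and that of Wang and Sitters \cite{WS} is an $(11/6,3/2)$-approximation. For makespan $(1.75+\gamma)T$, the main results of \cite{SY} give the cost factor $1/(0.5+2\gamma)$ when $\gamma$ is at least about $0.064$, and $1+1/\gamma$ for every $\gamma>0$. The same paper shows that no factor below $1/(0.75+\gamma)$ can be guaranteed relative to its relaxations. These upper and lower bounds differ for all $\gamma<1/4$, and at $\gamma=0$ no finite cost factor was known.

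We close this gap, and then go below makespan $1.75$ while keeping the cost factor constant.

\subsection{Our Results}

All our algorithms are deterministic and run in polynomial time. They round one of two relaxations, both defined in Section~\ref{sec:prelim}: the relaxation \LP{} of \cite{EKS}, and a polynomial-size strengthening \LPp. Table~\ref{tab} compares the old and new bounds.

\medskip
\noindent\textbf{Upper Bounds:} The first theorem attains the lower bound of \cite{SY}.

\begin{theorem}\label{thm:tradeoff}
For every $0\le\gamma\le1/4$, \GB{} has a $\big(1.75+\gamma,\ 1/(0.75+\gamma)\big)$-approximation. The cost guarantee holds relative to the value of \LP.
\end{theorem}

The second theorem is our main result.

\begin{theorem}\label{thm:main}
\GB{} has a $(101/60,\ 3/2)$-approximation. The cost guarantee holds relative to the value of \LPp.
\end{theorem}

\begin{corollary}\label{cor:makespan}
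Minimizing the makespan in \GB{} has a $101/60$-approximation, and the integrality gap of the configuration LP for \GB{} is at most $101/60<1.684$.
\end{corollary}

To our knowledge, this is the first polynomial-time algorithm for general \GB{} with ratio below $1.75$.

\begin{table}[ht]
\centering
\begin{tabular}{l|cccc}
makespan factor & $2$ & $11/6$ & $7/4$ & $101/60$\\ \hline
previous cost factor & $1$ & $3/2$ & unbounded & no algorithm\\
cost factor in this paper & $1$ & $6/5$ & $4/3$ & $3/2$\\
lower bound relative to the relaxation & $1$ & $6/5$ & $4/3$ & $60/41$
\end{tabular}
\caption{Bicriteria bounds for \GB.}\label{tab}
\end{table}

\noindent\textbf{Lower Bounds:} The first part of the next theorem is the example of \cite{SY}, which we restate for \LPp. It shows that Theorem~\ref{thm:tradeoff} is optimal for both relaxations. The second part limits any further improvement of the makespan through \LPp.

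\begin{theorem}\label{thm:lower}
Let $\epsilon>0$ and $T=1$.
\begin{enumerate}
\item For every $1<\alpha<2$ there is an instance on which \LPp{} has value at most $\alpha-1+\epsilon$, while every orientation with makespan at most $\alpha$ costs $1$.
\item There is an instance on which \LPp{} is feasible, while every orientation has makespan at least $5/3-\epsilon$.
\end{enumerate}
\end{theorem}

The integrality gap of \LPp{} therefore lies between $5/3$ and $5/3+1/60$. We have not been able to determine it exactly. Our lower bounds concern the relaxations only, and the best ratio achievable in polynomial time remains open between $3/2$ and $101/60$.

\medskip
\noindent\textbf{Extensions:} In the problem $\GBUH(\beta)$ of \cite{SY}, the largest weight is $1$ and the input may also contain \emph{light hyperedges}. A light hyperedge $e$ can be assigned to any one of its vertices, and its weight $p_{e,u}\le\beta$ may depend on the vertex $u$.

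\begin{theorem}\label{thm:hyper}
Let $0\le\beta\le1$. For every $\max\{0,\beta/2-1/4\}\le\gamma\le1/4$, $\GBUH(\beta)$ has a $(1.75+\gamma,\,1/(0.75+\gamma))$-approximation. If $\beta\le7/20$, it also has a $(101/60,\,3/2)$-approximation.
\end{theorem}

For $1/2\le\beta<1$ the makespan ratio is $3/2+\beta/2$, and we show that this equals the integrality gap of both relaxations. The previous ratio in this range was $5/3+\beta/3$. It is due to Huang and Ott \cite{HO} for related weights and $\beta\ge4/7$, and to \cite{SY} in general.

\subsection{Our Techniques}

We keep the two-step outline of Wang and Sitters \cite{WS} and Schwartz and Yeheskel \cite{SY}: a local step treats each edge by itself, and a global step applies the rounding of \cite{ST}. In those papers the local step either orients an edge or leaves it unchanged. Our local step moves the fractional value $x$ of an edge continuously to a new value $y$.

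To see how $y$ should be chosen, consider a vertex with one edge of weight $1$ and otherwise only edges of weight at most $s$. The rounding of \cite{ST} gives it load at most $2-x+sy$ when $y>0$. This bound is constant along lines of slope $1/s$, which suggests stretching $x$ linearly away from $1/2$. A full stretch would overload the endpoints of edges whose weight $p$ is only a little above $s$. We therefore cap the stretch so that $sy\le px$ at both endpoints. With this cap, Theorem~\ref{thm:tradeoff} has a short proof.

For Theorem~\ref{thm:main} we take $s$ slightly above $1/3$. A vertex may now receive two or three large edges. In the difficult cases we use local configuration constraints to show that the remaining edges it can receive are light. These constraints come from the configuration LP of Bansal and Sviridenko \cite{BS}, and we impose them only on edges heavier than $1/6$. Their simplest consequence, that two edges which do not fit together have total fraction at most $1$, is one of the Set constraints of \cite{SY}.

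\subsection{Additional Related Work}

For unrelated machines, Lenstra, Shmoys and Tardos \cite{LST} gave a $2$-approximation and proved hardness below $3/2$. For restricted assignment, Svensson \cite{Sve} showed that the gap of the configuration LP is below $2$, and Jansen and Rohwedder \cite{JR17} lowered the bound to $11/6$. If an edge may have different weights at its two endpoints, that gap is $2$ \cite{EKS,VW}. With only two distinct weights, \GB{} has a $3/2$-approximation \cite{CS,HO,PS}. Shavit \cite{Sha1,Sha2} showed that the Wang--Sitters scheme cannot guarantee less than $11/6$, either by changing its threshold or by choosing the best matching in its global step. Those results do not apply here, because we change the fractional values from which the matching problem is built.

\medskip
\noindent\textbf{Paper Organization:} Section~\ref{sec:prelim} defines the relaxations and recalls the rounding of \cite{ST}. Section~\ref{sec:framework} develops the framework and proves Theorems~\ref{thm:tradeoff} and~\ref{thm:main}. Section~\ref{sec:lower} gives the lower bounds, and Section~\ref{sec:hyper} treats hyperedges.

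\section{Preliminaries}\label{sec:prelim}

We scale the weights so that $T=1$. If some $p_e>1$ we report that the target is impossible, so assume $p_e\le1$ throughout. Let $\delta(u)$ be the set of edges incident to $u$. A \emph{fractional orientation} is a vector $x\ge0$ with $\sum_{u\in e}x_{e,u}=1$ for every edge $e$. Its cost is $c(x)=\sum_{e}\sum_{u\in e}c_{e,u}x_{e,u}$.

The relaxation \LP{} minimizes $c(x)$ over fractional orientations that satisfy, for every $u\in V$,
\[
\sum_{e\in\delta(u)}p_ex_{e,u}\le1\quad\text{(Load)},\qquad\qquad
\sum_{e\in\delta(u):\,p_e>1/2}x_{e,u}\le1\quad\text{(Star)}.
\]
A \emph{configuration} at $u$ is a possibly empty set of edges of $\delta(u)$, each of weight more than $1/6$, with total weight at most $1$. The relaxation \LPp{} adds a variable $z_{u,C}\ge0$ for each vertex $u$ and each configuration $C$ at $u$, with the constraints
\[
\sum_Cz_{u,C}=1,\qquad
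\sum_{C\ni e}z_{u,C}=x_{e,u}\quad\text{for all }e\in\delta(u)\text{ with }p_e>1/6.
\]
A configuration has at most five edges, so \LPp{} has polynomial size. Every orientation with makespan at most $1$ gives a solution of both relaxations with the same cost. If the relaxation in use is infeasible, we report that the target is impossible. Otherwise its value is at most $C(T)$.

Let $y$ be a fractional orientation. At each vertex $u$, list the edges with $y_{e,u}>0$ by non-increasing weight, breaking ties arbitrarily. In this order, pour $y_{e,u}$ units of each edge into \emph{slots} $1,2,\dots$ of capacity $1$. A new slot is opened only when the previous one is full and more remains to be poured. An edge \emph{belongs} to a slot if a positive amount of it is there. The \emph{top} of a slot is the first edge that belongs to it. Since $y_{e,u}\le1$, different slots of $u$ have different tops.

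\begin{theorem}[Shmoys and Tardos \cite{ST}]\label{thm:ST}
Given $y$, one can find in polynomial time an orientation of cost at most $c(y)$ in which the edges oriented toward each vertex $u$ are matched to distinct slots of $u$ to which they belong. In particular, the load of $u$ is at most the total weight of the tops of its slots.
\end{theorem}

This follows from the integrality of the bipartite matching polytope. It requires no load constraint on $y$, and it also holds for hyperedges with unrelated weights.

\section{The General Framework and Graph Balancing}\label{sec:framework}

The framework has two parameters, $0\le a\le1/3$ and $1-2a\le s\le1$. An edge is \emph{large} if $p_e>s$, and \emph{small} otherwise. For $x\in[0,1]$ define
\[
g(x)=\min\Big\{1,\ \max\Big\{0,\ \frac{x-a}{1-2a}\Big\}\Big\}.
\]
Then $g(1-x)=1-g(x)$ and $g(x)\le x/(1-a)$. For the inequality, note that $g$ is convex on $[0,1-a]$ with $g(0)=0$ and $g(1-a)=1$. Given an optimal solution $x$ of the relaxation, the algorithm performs two steps.

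\begin{quote}
\textit{Local Step.} For each small edge $e$ and $u\in e$, set $y_{e,u}=x_{e,u}$. For each large edge $e$ and $u\in e$, let $y_{e,u}$ be the point nearest to $g(x_{e,u})$ in the interval
\[
I_{e,u}=\Big[\,1-\frac{p_e(1-x_{e,u})}{s},\ \ \frac{p_ex_{e,u}}{s}\,\Big].
\]
\textit{Global Step.} Round $y$ by Theorem~\ref{thm:ST}.
\end{quote}

For a large edge $e$ and $u\in e$, define
\[
\sigma_{e,u}=p_ex_{e,u}-sy_{e,u},\qquad \tau_{e,u}=p_e(1-x_{e,u})-s(1-y_{e,u}).
\]
These two numbers add up to the excess weight $p_e-s$. Informally, $\sigma_{e,u}$ is the part of the excess that the Load constraint of $u$ has already paid for. We call $e$ \emph{prepaid} at $u$ if $\tau_{e,u}=0$.

\begin{lemma}\label{lem:local}
The vector $y$ is a fractional orientation. Moreover, for every large edge $e$ and $u\in e$, with subscripts omitted:
\begin{enumerate}
\item $y\le x/(1-a)$;
\item $\sigma\ge0$ and $\tau\ge0$;
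\item if $y>0$ and $e$ is not prepaid at $u$, then
\[
x\ge a+(1-2a)y\qquad\text{and}\qquad \tau\le ap-(1-y)\big(s-(1-2a)p\big).
\]
\end{enumerate}
In particular, $\tau\le ap$ whenever $y>0$.
\end{lemma}

\begin{proof}
Since $p>s$, the interval $I$ contains $x$. So $y$ lies between $x$ and $g(x)$, which gives $y\in[0,1]$ and part~1. For a loop, $x=g(x)=1$ and hence $y=1$. For $e=(u,v)$, the reflection $t\mapsto1-t$ maps $I_{e,u}$ to $I_{e,v}$ and $g(x_{e,u})$ to $g(x_{e,v})$. Hence $y_{e,u}+y_{e,v}=1$.

Part~2 restates $y\in I$. If $\tau>0$, then $y$ is not the left endpoint of $I$, so $y\le g(x)$. If also $y>0$, then $y\le(x-a)/(1-2a)$. This is the first inequality of part~3. Rewriting it as $1-x\le a+(1-2a)(1-y)$ and substituting into the definition of $\tau$ gives the second. The last assertion follows because $s\ge1-2a\ge(1-2a)p$.
\end{proof}

\noindent\textbf{Orientation Cost:} Part~1 of Lemma~\ref{lem:local} and Theorem~\ref{thm:ST} give the following bound.

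\begin{lemma}\label{lem:cost}
The output has cost at most $c(y)\le c(x)/(1-a)$.
\end{lemma}

\noindent\textbf{Makespan:} For the rest of Section~\ref{sec:framework}, fix a vertex $u$ and omit it from subscripts. Write $x(S)=\sum_{e\in S}x_e$, and similarly $y(S)$. We use the following notation.
\begin{itemize}
\item $L$ is the set of large edges in $\delta(u)$, $Y=y(L)$, and $k=\lceil Y\rceil$.
\item $e_j$ is the top of slot $j$, and $P_j$ is its weight. Thus $e_j$ is large exactly when $j\le k$.
\item $w=P_{k+1}$ if slot $k+1$ exists, and $w=0$ otherwise. Thus $w\le s$.
\item $A$ consists of the edges in the list of $u$ up to and including $e_k$, with $A=\emptyset$ if $k=0$. Every $e\in A$ has $y_e>0$ and $p_e\ge P_k$. Also $y(A)>k-1$.
\end{itemize}
Define the affine function
\begin{equation}\label{eq:Lambda}
\Lambda(t)=1+\sum_{j=1}^kP_j-(k-1)t-\sum_{e\in L}(p_ex_e-ty_e).
\end{equation}
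Its slope $Y-k+1$ is positive. For $t\le s$, each term $p_ex_e-ty_e$ is at least $\sigma_e\ge0$, so omitting such terms gives an upper bound on $\Lambda(t)$. The next lemma refines the slot analysis of \cite{ST}.

\begin{lemma}\label{lem:load}
The load of $u$ is at most $\Lambda(w)$, and hence at most $\Lambda(t)$ for every $t\ge w$.
\end{lemma}

\begin{proof}
If there is no slot $k+1$, the load is at most $\sum_{j\le k}P_j$, which is at most $\Lambda(0)$ by the Load constraint. So assume that slot $k+1$ exists.

The \emph{volume} of a slot is the sum, over its edges, of weight times amount. If slot $j+1$ exists, then slot $j$ is full and its volume is at least $P_{j+1}$. So $\sum_{j>k}P_j$ is at most $w$ plus the total volume of the slots after slot $k$. Those slots contain only small edges. Small edges have $y_e=x_e$, so their total volume is at most $1-\sum_{e\in L}p_ex_e$. The first $k$ slots contain $k-Y$ units of small edges, each of weight at least $w$. The load is therefore at most
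\[
\sum_{j\le k}P_j+w+1-\sum_{e\in L}p_ex_e-(k-Y)w=\Lambda(w).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:debt}
We have $\Lambda(s)\le1+s+\sum_{j=1}^k\tau_{e_j}$. If $A$ contains a prepaid edge, this remains true after deleting a suitable one of the $k$ summands.
\end{lemma}

\begin{proof}
By \eqref{eq:Lambda} and $P_j-s=\sigma_{e_j}+\tau_{e_j}$,
\[
\Lambda(s)=1+s+\sum_{j\le k}\tau_{e_j}-\sum_{e\in L\setminus\{e_1,\dots,e_k\}}\sigma_e .
\]
This gives the first claim. Let $f\in A$ be prepaid. If $f$ is one of the tops, its summand is zero. Otherwise $\sigma_f=p_f-s\ge P_k-s\ge\tau_{e_k}$, so the term $-\sigma_f$ cancels the summand $\tau_{e_k}$.
\end{proof}

\subsection{Graph Balancing -- The Tight Tradeoff}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Apply the framework to \LP{} with $a=1/4-\gamma$ and $s=1-2a$. Lemma~\ref{lem:cost} gives the cost factor $1/(0.75+\gamma)$. We show that the load of $u$ is at most $1+s+a=1.75+\gamma$.

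Since $s\ge1/2$, the Star constraint gives $x(L)\le1$. Hence $Y\le1/(1-a)\le4/3$ and $k\le2$. Each $\tau_{e_j}$ with $j\le k$ is at most $a$. So for $k\le1$ the bound follows from Lemmas~\ref{lem:load} and~\ref{lem:debt}.

Let $k=2$, so that $|A|\ge2$ and $y(A)>1$. If no edge of $A$ were prepaid, Lemma~\ref{lem:local} would give
\[
x(A)\ge a|A|+(1-2a)y(A)>2a+(1-2a)=1,
\]
contradicting $x(L)\le1$. So $A$ contains a prepaid edge. Only one summand then remains in Lemma~\ref{lem:debt}, and the load is again at most $1+s+a$.
\end{proof}

\subsection{Graph Balancing -- A Makespan Below $7/4$}\label{sec:below}

We now apply the framework to \LPp{} with
\[
a=\frac13,\qquad s=\frac7{20},\qquad\text{so that}\qquad 1+s+\frac13=\frac53+\frac1{60}=\frac{101}{60}.
\]
Let $C$ be a random configuration at $u$, drawn with the probabilities $z_{u,C}$. Then $\Pr[e\in C]=x_e$ whenever $p_e>1/6$. Since $s>1/3$, a configuration contains at most two large edges. Hence $x(L)\le2$. As $y_e\le\frac32x_e$ for large edges, we get $Y\le3$ and $k\le3$. Also, for distinct large edges $e$ and $f$,
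\begin{equation}\label{eq:pair}
p_e+p_f>1\quad\Longrightarrow\quad x_e+x_f\le1.
\end{equation}
If a large edge $e$ has $y_e>0$ and is not prepaid, then Lemma~\ref{lem:local} and $s\ge1/3$ give
\begin{equation}\label{eq:third}
x_e\ge\frac{1+y_e}{3},\qquad \tau_e\le\frac{p_e-(1-y_e)(1-p_e)}{3}.
\end{equation}

The following two lemmas handle the cases $k=2$ and $k=3$.

\begin{lemma}\label{lem:two}
If $k=2$, the load of $u$ is at most $101/60$.
\end{lemma}

\begin{lemma}\label{lem:three}
If $k=3$, the load of $u$ is at most $101/60$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:cost} gives the cost factor $3/2$. If $k\le1$, the load of $u$ is at most $1+s+1/3$ by Lemmas~\ref{lem:local}, \ref{lem:load} and~\ref{lem:debt}. The other cases are Lemmas~\ref{lem:two} and~\ref{lem:three}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:makespan}]
Scale the weights to integers. By binary search, find an integer $T$ such that the algorithm succeeds for $T$ and reports that $T-1$ is impossible. The optimum is then at least $T$, and the output has makespan at most $101T/60$.

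A solution of the configuration LP gives each vertex a distribution over sets of incident edges of total weight at most $T$, whose marginals form a fractional orientation. These marginals satisfy the Load and Star constraints. Deleting the edges of weight at most $T/6$ from each set gives a solution of \LPp, which the algorithm rounds.
\end{proof}

We need two auxiliary lemmas. The first bounds the sum of two values of $\tau$.

\begin{lemma}\label{lem:pair}
Let $e,f\in A$ be distinct, with $p_e\ge p_f$ and $2p_e+p_f\le2$. Then $\tau_e+\tau_f\le1/3$.
\end{lemma}

\begin{proof}
We have $\tau_e\le p_e/3$ and $\tau_f\le p_f/3$. This suffices if one of the two edges is prepaid or if $p_e+p_f\le1$. Otherwise \eqref{eq:pair} and \eqref{eq:third} give $y_e+y_f\le3(x_e+x_f)-2\le1$. Using \eqref{eq:third} again, together with $1-p_f\ge1-p_e$,
\[
3(\tau_e+\tau_f)\le p_e+p_f-(2-y_e-y_f)(1-p_e)\le2p_e+p_f-1\le1.\qedhere
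\]
\end{proof}

The second auxiliary lemma bounds the weight $w$ of the first small top. It is the only place where the configuration constraints are applied to small edges.

\begin{lemma}\label{lem:next}
Suppose that $|A|\ge3$ and that no edge of $A$ is prepaid. Let $q=P_k$.
\begin{enumerate}
\item If $k=3$, then $w\le\max\{1/6,\,1-2q\}$.
\item If $k=2$ and $P_1+q>1$, then $w\le\max\{1/6,\,1-2q,\,1-P_1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $w>\max\{1/6,1-2q\}$. Let $W$ be the set of edges that follow $e_k$ in the list, up to and including $e_{k+1}$. They all have weight at least $w>1/6$, and $y(A)+y(W)>k$.

Give a score of $3$ to each edge of $A$, a score of $3/2$ to each large edge of $W$, and a score of $1$ to each small edge of $W$. All other edges score $0$. Let $\phi(C)$ be the total score of $C$. We have $3x_e\ge1+y_e$ on $A$ by \eqref{eq:third}, $\frac32x_e\ge y_e$ on large edges, and $x_e=y_e$ on small edges. Therefore
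\begin{equation}\label{eq:score}
\Ex[\phi(C)]\ge|A|+y(A)+y(W)>k+3.
\end{equation}
On the other hand, every configuration has $\phi(C)\le6$:
\begin{itemize}
\item If $C$ has two edges of $A$, the remaining capacity is at most $1-2q<w$. So $C$ has no edge of $W$.
\item If $C$ has one edge of $A$, the remaining capacity is less than $2/3$. So $C\cap W$ consists either of at most three small edges, or of one large edge and at most one small edge. In both cases it scores at most $3$.
\item If $C$ has no edge of $A$, each $e\in C$ scores at most $6p_e$.
\end{itemize}
For $k=3$ this contradicts \eqref{eq:score}, which proves part~1.

For part~2, assume also that $w>1-P_1$. A configuration containing $e_1$ then contains no other edge of $A\cup W$, so it scores $3$. Since $x_{e_1}>1/3$, we get $\Ex[\phi(C)]\le6-3x_{e_1}<5$. This again contradicts \eqref{eq:score}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
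Write $P=P_1$ and $q=P_2$. If $A$ contains a prepaid edge, Lemma~\ref{lem:debt} gives $\Lambda(s)\le1+s+1/3$. If $2P+q\le2$, Lemmas~\ref{lem:debt} and~\ref{lem:pair} give the same bound. So assume that no edge of $A$ is prepaid and that $2P+q>2$. In particular, $P+q>1$.

By \eqref{eq:third}, $x(A)\ge(|A|+y(A))/3>1$. Hence some configuration contains two edges of $A$. Neither of them is $e_1$, because $P+q>1$. It follows that
\[
|A|\ge3,\qquad s<q\le\tfrac12,\qquad P>1-\tfrac q2\ge\tfrac34 .
\]

Let $t=\max\{w,q/3\}$. Since $q/3\le t\le s$, we can write
\[
t=(1-\lambda)\frac q3+\lambda s,\qquad\text{where}\qquad\lambda=\frac{3t-q}{3s-q}\in[0,1].
\]
Every $e\in A\setminus\{e_1\}$ satisfies $p_ex_e\ge q(1+y_e)/3$ by \eqref{eq:third}, and $p_ex_e\ge sy_e$ because $\sigma_e\ge0$. Combining these with the coefficients $1-\lambda$ and $\lambda$ gives
\[
p_ex_e-ty_e\ge(1-\lambda)\frac q3 .
\]
For $e_1$, inequality \eqref{eq:third} gives
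\[
P-(Px_{e_1}-ty_{e_1})\le\frac{2P}3+y_{e_1}\Big(t-\frac P3\Big)\le M,
\qquad\text{where}\quad M=\max\Big\{\frac{2P}3,\ \frac P3+t\Big\}.
\]
In \eqref{eq:Lambda}, keep only the terms of $e_1$ and of two other edges of $A$. The load of $u$ is then at most
\begin{equation}\label{eq:two}
\Lambda(t)\le1+M+q-t-2(1-\lambda)\frac q3=1+M+\lambda(q-s).
\end{equation}
By Lemma~\ref{lem:next}, one of the following cases holds.

\smallskip
\noindent\textbf{Case 1:} $w\le\max\{1/6,1-2q\}$. Since $q/3\le1/6$, we also have $t\le\max\{1/6,1-2q\}<1/3$. Hence $M\le2/3$, and by \eqref{eq:two} it suffices to show that
\[
\lambda(q-s)=\frac{(3t-q)(q-s)}{3s-q}\le\frac1{60}.
\]
If $t\le1/6$, the numerator is at most $(\frac12-q)(q-s)\le(3/40)^2$ and the denominator is at least $11/20$. The quotient is then at most $9/880<1/60$. If $t\le1-2q$, the numerator is at most $(3-7q)(q-s)$, and
\[
(3s-q)-60(3-7q)(q-s)=420q^2-328q+\frac{1281}{20}.
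\]
This quadratic has discriminant $107584-107604<0$, so it is positive, as required.

\smallskip
\noindent\textbf{Case 2:} $1/6<w\le1-P$. Now $P<5/6$ and $t=w<1/4<P/3$, so $M=2P/3<5/9$. Moreover $\lambda\le t/s<5/7$ and $q-s\le3/20$, so $\lambda(q-s)<3/28<1/9$. By \eqref{eq:two}, the load is less than $5/3$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:three}]
We first show that $P_1\le2/3$. Suppose not. Then $P_1/s>3/2$, so the left endpoint of $I_{e_1,u}$ is at most
\[
1-\tfrac32(1-x_{e_1})\le1-g(1-x_{e_1})=g(x_{e_1}).
\]
Hence $0<y_{e_1}\le g(x_{e_1})$, and so $y_{e_1}\le3x_{e_1}-1$. No configuration contains both $e_1$ and another large edge, so $x(L\setminus\{e_1\})\le2(1-x_{e_1})$. It follows that $Y\le(3x_{e_1}-1)+3(1-x_{e_1})=2$, which contradicts $k=3$.

Lemma~\ref{lem:pair} therefore applies to any two edges of $A$. If $A$ contains a prepaid edge, only two summands remain in Lemma~\ref{lem:debt}, and $\Lambda(s)\le1+s+1/3$. So assume that no edge of $A$ is prepaid. By \eqref{eq:third},
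\[
2\ge x(A)\ge\frac{|A|+y(A)}3>\frac{|A|+2}3 .
\]
Hence $A=\{e_1,e_2,e_3\}$. Since $y(A)>2$, we have $y_{e_1}+y_{e_2}>1$. Then \eqref{eq:third} gives $x_{e_1}+x_{e_2}>1$, and \eqref{eq:pair} gives $P_1+P_2\le1$. In particular, $q=P_3$ is at most $1/2$.

Next we bound $\Lambda$ at $1/6$ and at $s$. Let $r_j=1-y_{e_j}$ and $R=r_1+r_2+r_3\in[0,1)$. By \eqref{eq:third}, $1-x_{e_j}\le(1+r_j)/3$. Keeping only the terms of $A$ in \eqref{eq:Lambda},
\begin{align*}
\Lambda(1/6)&\le1+\sum_{j=1}^3P_j(1-x_{e_j})+\frac{1-R}6
\le1+\frac{P_1+P_2+P_3}{3}+\frac{RP_1}3+\frac{1-R}6\\
&=1+(1-R)\Big(\frac{P_1+P_2+P_3}3+\frac16\Big)+R\cdot\frac{(P_1+P_2)+(P_1+P_3)}3\ \le\ \frac53 .
\end{align*}
Omitting all the terms of $L$ in \eqref{eq:Lambda},
\[
\Lambda(s)\le1+P_1+P_2+q-2s\le\frac53+\Big(q-\frac{11}{30}\Big).
\]
If $w\le1/6$ or $q\le11/30$, one of these two bounds shows that the load is at most $5/3$. Otherwise Lemma~\ref{lem:next} gives $1/6<w\le1-2q$. Since $\Lambda$ is affine and $s-1/6=11/60$,
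\[
\Lambda(w)\le\frac53+\frac{60}{11}\Big(w-\frac16\Big)\Big(q-\frac{11}{30}\Big)
\le\frac53+\frac{120}{11}\Big(\frac5{12}-q\Big)\Big(q-\frac{11}{30}\Big).
\]
The last two factors sum to $1/20$, so their product is at most $1/1600$. Thus $\Lambda(w)\le5/3+3/440<101/60$.
\end{proof}

\section{Lower Bounds on Makespan and Cost}\label{sec:lower}

We say that a vertex has \emph{dedicated load} $\ell$ if it carries loops of total weight $\ell$, each of weight at most $1/6$. Such loops appear in the Load constraint but in no configuration. Every solution of \LPp{} gives a solution of \LP, so the bounds below hold for both relaxations.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For part~1 we use the example of \cite{SY}. We may assume $\epsilon<2-\alpha$. Join $u$ and $v$ by an edge $e$ of weight $1$, and give $u$ dedicated load $\alpha-1+\epsilon$. Let $c_{e,v}=1$, and let all other costs be $0$. Setting $x_{e,v}=\alpha-1+\epsilon$ gives a solution of \LPp{} with cost $\alpha-1+\epsilon$. Orienting $e$ toward $u$ gives load $\alpha+\epsilon$, so every orientation with makespan at most $\alpha$ costs $1$.

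For part~2, choose an integer $h\ge1$ with $2^{-h}/6\le\epsilon$, and let $d_i=2^{i-h}/6$ for $0\le i\le h$. We build rooted gadgets $H_0,\dots,H_h$. The root of $H_i$ has an \emph{exit edge} of weight $1/2$, whose other endpoint lies outside the gadget. The exit edge has fraction $1/3+d_i$ at the root and $2/3-d_i$ at its other endpoint. We show by induction that the constraints of \LPp{} hold at all vertices of $H_i$, and that every orientation with makespan below $5/3-d_0$ directs the exit edge away from the root.

The gadget $H_0$ has a vertex $u$ with dedicated load $2/3-d_0$ and a root $v$ with dedicated load $1/6+d_0/2$. They are joined by an edge of weight $1$, with fraction $1/3+d_0$ at $u$. Both fractional loads equal $1$. The two non-loop edges at $v$ have total fraction $1$, so singleton configurations suffice there. In an orientation with makespan below $5/3-d_0$, the unit edge must enter $v$. The exit edge cannot enter $v$ as well, since the load would be $5/3+d_0/2$.

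The gadget $H_{i+1}$ consists of two copies of $H_i$ and a new root with dedicated load $1/6$. The exit edges of both copies end at the new root. Its three non-loop edges have total fraction
\[
2(2/3-d_i)+(1/3+d_{i+1})=5/3,
\]
so its fractional load is $1$. Three numbers in $[0,1]$ with sum at most $2$ are the marginals of a distribution over sets of size at most two, so the configuration constraints can be met. By induction, the exit edges of both copies enter the new root. Its own exit edge must then leave, since otherwise the load would be $5/3$.

Finally, take two copies of $H_h$ and identify their exit edges, so that a single edge joins the two roots. Its fraction is $1/3+d_h=1/2$ at each end, so \LPp{} is feasible. This edge cannot point away from both roots. Hence every orientation has makespan at least $5/3-d_0\ge5/3-\epsilon$.
\end{proof}

The loops can be made arbitrarily light, so part~2 remains true if the cutoff $1/6$ in \LPp{} is replaced by any smaller positive constant. It does not apply to the full configuration LP.

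\section{Extending Graph Balancing to Light Unrelated Hyperedges}\label{sec:hyper}

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
If $\beta=1$, then $\gamma=1/4$ and the claim is the $(2,1)$-approximation of \cite{ST}. Let $\beta<1$. Some ordinary edge then has weight $1$, so every target $T<1$ is impossible. After scaling by $T\ge1$, the light hyperedges still have weights at most $\beta$.

Define both relaxations with $p_{e,u}$ in place of $p_e$ at each vertex $u$. We use $s=1/2+2\gamma$ for the first claim and $s=7/20$ for the second, with the same values of $a$ as before. In both cases $s\ge\beta$, so every light hyperedge is small at each of its vertices, and the Local Step leaves it unchanged. The assumption that an edge has at most two endpoints and a single weight was used only in Lemma~\ref{lem:local}, and only for large edges. All later arguments concern one vertex at a time, so they apply unchanged.
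\end{proof}

\noindent\textbf{Tightness:} Let $1/2\le\beta<1$, $b=(1-\beta)/2$ and $n\ge1/b$. For $i=1,\dots,n$, join $u_i$ and $v_i$ by an edge of weight $1$. Give $u_i$ dedicated load $1-b$, and give $v_i$ dedicated load $b-\beta/n$. Add one hyperedge of weight $\beta$ on $\{v_1,\dots,v_n\}$.

Assign fraction $b$ of each unit edge to $u_i$, and spread the hyperedge uniformly. All fractional loads equal $1$. The non-loop edges at $v_i$ have total fraction $1-b+1/n\le1$, so \LPp{} is feasible. In any orientation, some $v_i$ receives the hyperedge. Then either $u_i$ has load $2-b=(3+\beta)/2$, or $v_i$ has load $(3+\beta)/2-\beta/n$. Letting $n$ grow shows that both relaxations have integrality gap exactly $3/2+\beta/2$.\footnote{For $\beta=1/2$ this is $7/4$. The instances of \cite{SY} with gap $11/6$ have heavy edges whose weights differ at their two endpoints, so they lie outside the problem considered here.}

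\end{document}
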